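\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmn}{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Sect}{Sec}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ol}{\overline}

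\begin{document}
\title{Polydiscs over perfectoid fields and\\ a non-abelian Coates--Greenberg theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a smooth proper variety with potentially good reduction over a perfectoid field, we determine the closure of the set of rational points in the space of sections of the geometrically pro-$p$ fundamental group. For abelian varieties, this is a theorem of Coates and Greenberg. We also classify the forms of open polydiscs over a perfectoid field, including the wildly ramified ones.
\end{abstract}

\section*{Introduction}
Let $F$ be a non-archimedean field whose residue field $k$ has characteristic $p>0$, and let $G_F$ be its absolute Galois group. Let $X$ be a smooth geometrically connected variety over $F$ with a rational point $x$. We write $\Pi$ for the maximal pro-$p$ quotient of the geometric fundamental group of $X$ at $x$. Torsors of paths give the non-abelian Kummer map
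\[
 \kappa \colon X(F) \to H^1(G_F,\Pi).
\]
To know the closure of the image of $\kappa$ is to know which twists of the \'etale Galois covers of $X$ of $p$-power degree have a rational point.

If $X$ is an abelian variety in characteristic zero, then $\Pi$ is its Tate module. Coates--Greenberg computed the image of the Kummer map in \cite{CG} over any deeply ramified extension of $\bQ_p$, for example $\bQ_p(\mu_{p^\infty})$. Their main point is that every cohomology class with values in the torsion of the formal group comes from a rational point. This describes the local condition at $p$ in the Iwasawa theory of abelian varieties. The deeply ramified extensions of $\bQ_p$ are those whose completions are perfectoid. Analogues for Bloch--Kato groups of $p$-adic representations were studied by Berger in \cite{Berger} and by Ponsinet in \cite{Pon}. All of these results have abelian coefficients. The map $\kappa$ for non-abelian $\Pi$ and its unipotent version have been studied over finite extensions of $\bQ_p$, in the work of Kim on Selmer varieties (\cite{Kim}) and in connection with the section conjecture (\cite{Hoshi}, \cite{Stix}). To our knowledge, no non-abelian form of the Coates--Greenberg theorem was known, even for curves.

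The formal fibers of a variety with potentially good reduction are forms of an open polydisc. Ducros proved in \cite{Duc} that a form which splits over a tamely ramified extension is itself a polydisc, and Fantini--Turchetti studied forms of annuli in \cite{FT}. The theorem of Ducros fails for wildly ramified extensions, and it leaves open the classification of the wild forms.

In this paper, we solve both problems over a perfectoid field of any characteristic.

\begin{thmn}
Assume that $F$ is perfectoid.
\begin{itemize}
\item
Assume that $X$ has a smooth proper model $\cX$ over $\cO_F$. Let $\Pi_0$ be the geometric pro-$p$ fundamental group of the special fiber. A class in $H^1(G_F,\Pi)$ lies in the closure of $\kappa(X(F))$ if and only if its image in $H^1(G_F,\Pi_0)$ lies in the closure of the set of classes of the points of $\cX(k)$.
\item
Let $Y$ be a geometrically connected torsor over a form of the open unit polydisc, under a finite \'etale $F$-group $P$ of $p$-power order. Then every $P$-torsor over $F$ is a fiber of $Y$.
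\item
For a finite Galois extension $L$ of $F$ with residue field $k_L$, the forms of the $d$-dimensional open unit polydisc that split over $L$ are classified by the conjugacy classes of semilinear actions of $\Gal(L/F)$ on $k_L[[x_1,\ldots,x_d]]$.
\end{itemize}
\end{thmn}

These assertions are proved in Theorem \ref{proper}, Theorem \ref{spec} and Theorem \ref{class}. Theorem \ref{proper} allows potentially good reduction, and Theorem \ref{local} treats smooth models that are not proper. For example, $\kappa$ has dense image if $X$ is a curve with good reduction of $p$-rank zero. The second assertion characterizes perfectoid fields (Proposition \ref{converse}). It is false for general finite groups (Remark \ref{nonp}), and we do not describe the closure of the rational points for the full \'etale fundamental group.

In Section \ref{Forms}, we study forms of polydiscs. In Subsection \ref{ssAv}, we recall Tate's averaging argument from \cite{Tate}. In Subsection \ref{ssPt}, we construct a rational point on any form by successive approximation. This is a non-linear version of the argument for formal groups in \cite{CG}. In Subsection \ref{ssCl}, we classify the forms. In Subsection \ref{ssEx}, we show that every form is exhausted by polydiscs over $F$.

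In Section \ref{Tors}, we study torsors under $p$-groups. In Subsection \ref{ssMon}, we prove a maximum principle, which shows that a connected torsor over a polydisc has only one point above a suitable monomial point. In Subsection \ref{ssDes}, we show that the residue field of this point is again the residue field of a monomial point over $F$. This produces rational points on all twists of the torsor in Subsection \ref{ssSp}.

In Section \ref{Kum}, we apply these results to the Kummer map. In Subsection \ref{ssSec}, we attach a subgroup of $\Pi$ to each formal fiber. In Subsection \ref{ssIm}, we prove the main theorem, admitting Proposition \ref{inertia}, which identifies this subgroup with an inertia group. The proof of Proposition \ref{inertia} occupies Subsection \ref{ssIn}. It reduces the question to covers of degree $p$ and applies purity, as Raynaud did for curves in \cite{Ray}.

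\subsection*{Notation}
A non-archimedean field $L$ is complete with respect to a non-trivial absolute value. We write $\cO_L$, $\fm_L$ and $k_L$ for its valuation ring, its maximal ideal and its residue field. It is perfectoid if $|L^\times|$ is not discrete and the Frobenius map of $\cO_L/p$ is surjective. Such a field is perfect. Except in Proposition \ref{converse}, the field $F$ is perfectoid. We fix an algebraic closure $\ol{F}$, with completion $C$ and residue field $\ol{k}$.

Analytic spaces are those of Berkovich. Let $\bD^d_L(t)$ be the open polydisc of radius $t$ centered at the origin, and put $\bD^d_L=\bD^d_L(1)$. Let $\bB^d_L(r)$ be the closed polydisc of radius or polyradius $r$. Vectors and matrices carry the maximum norm. The symbol $O(\delta)$ stands for a term of norm at most $\delta$. A $p$-group over $F$ means a finite \'etale group scheme over $F$ of $p$-power order.

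\section{Forms of open polydiscs}\label{Forms}
Throughout this section, $L$ is a finite Galois extension of $F$ with Galois group $G$.

\subsection{Averaging}\label{ssAv}
The almost purity theorem for perfectoid fields gives $\Tr_{L/F}(\fm_L)=\fm_F$ (cf.~\cite[6.6]{GR}, \cite{Sch}). Since $|F^\times|$ is dense in $\bR_{>0}$, there are elements $a\in L$ such that
\begin{equation}\label{weight}
 \sum_{\sigma\in G}\sigma(a)=1
\end{equation}
and $|a|$ is arbitrarily close to $1$. Any such element satisfies $|a|\geq 1$.

Let $M$ be a normed $L$-vector space with a semilinear isometric action of $G$. For $m\in M$, we put $\Av(m)=\sum_{\sigma}\sigma(am)$. Then $\Av(m)$ is $G$-invariant, and \eqref{weight} gives
\begin{equation}\label{avest}
 \|\Av(m)-m\|\leq |a|\max_{\sigma\in G}\|\sigma(m)-m\|.
\end{equation}

\begin{lem}\label{van}
Let $M$ be a finite free $\cO_L$-module with a semilinear action of $G$. Then $H^i(G,\fm_LM)=0$ for $i=1,2$.
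\end{lem}
\begin{proof}
A $1$-cocycle $c$ is the coboundary of $-\sum_\tau\tau(a)c(\tau)$. For a $2$-cochain $c$, we put
\begin{equation}\label{bdef}
 b(\sigma)=\sum_{\tau\in G}\sigma\tau(a)\,c(\sigma,\tau).
\end{equation}
Then we have
\begin{equation}\label{db}
 \sigma b(\rho)-b(\sigma\rho)+b(\sigma)
 =\sum_{\tau}\sigma\rho\tau(a)
 \bigl(\sigma c(\rho,\tau)-c(\sigma\rho,\tau)+c(\sigma,\rho\tau)\bigr).
\end{equation}
This equals $c(\sigma,\rho)$ if $c$ is a cocycle. In both cases, the finitely many values of $c$ have norm less than $1$. Hence the cochains just constructed take values in $\fm_LM$ if $|a|$ is close to $1$.
\end{proof}

The iteration in the next proof follows Kazhdan's treatment of approximate representations in \cite{Kaz}.

\begin{lem}\label{linear}
Every semilinear action of $G$ on $k_L^d$ lifts to a semilinear action on $\cO_L^d$. Two lifts are conjugate by a matrix congruent to $1$ modulo $\fm_L$.
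\end{lem}
\begin{proof}
We lift the action of each $\sigma$ to a $\sigma$-semilinear automorphism $T_\sigma$ of $\cO_L^d$. We define matrices $c(\sigma,\tau)$ by
\[
 T_{\sigma\tau}=(1+c(\sigma,\tau))T_\sigma T_\tau,
\]
and put $\delta=\max\|c(\sigma,\tau)\|<1$. We take $a$ as in \eqref{weight} with $|a|^2\delta<1$. For a matrix $m$, we write $\sigma m$ for $T_\sigma mT_\sigma^{-1}$. Computing $T_{\sigma\rho\tau}$ in two ways, we obtain
\[
 \sigma c(\rho,\tau)-c(\sigma\rho,\tau)+c(\sigma,\rho\tau)
 =c(\sigma,\rho)+O(\delta^2).
\]
We define $b$ by \eqref{bdef}, so that $\|b(\sigma)\|\leq|a|\delta$. The identity \eqref{db} uses only the semilinearity of $m\mapsto\sigma m$. Hence we have
\[
 \sigma b(\rho)-b(\sigma\rho)+b(\sigma)=c(\sigma,\rho)+O(|a|\delta^2).
\]
If we replace $T_\sigma$ by $(1+b(\sigma))T_\sigma$, then $1+c(\sigma,\rho)$ is replaced by
\[
 (1+b(\sigma\rho))(1+c(\sigma,\rho))(1+\sigma b(\rho))^{-1}(1+b(\sigma))^{-1}
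 =1+O(|a|^2\delta^2).
\]
We repeat this operation with the same $a$. The operators converge to an action of $G$ with the given reduction.

Two lifts $M_1$ and $M_2$ define an action of $G$ on $\Hom(M_1,M_2)$, for which the identity matrix is invariant modulo $\fm_L$. By \eqref{avest}, its average is an equivariant map congruent to $1$ if $|a|$ is close to $1$.
\end{proof}

\subsection{Rational points}\label{ssPt}
\begin{defn}
A form of $\bD^d$ split by $L$ is an $F$-analytic space $B$ such that $B_L\simeq\bD^d_L$. A form of $\bD^d$ is a form split by some finite Galois extension of $F$.
\end{defn}

The ring of functions on $\bD_L^d$ bounded by $1$ is $R=\cO_L[[x_1,\ldots,x_d]]$. An automorphism of $\bD^d_L$ is given by an element $\varphi\in R^d$ such that $\varphi(0)\in\fm_L^d$ and the Jacobian matrix of $\varphi$ at $0$ is invertible over $\cO_L$. A form $B$ together with an isomorphism $B_L\simeq\bD_L^d$ gives a semilinear action of $G$ on $\bD_L^d$, and hence on $R$. Conversely, such an action preserves $\bB^d_L(t)$ for all $t<1$ close to $1$. Therefore it comes from a form, by Galois descent for affinoid algebras. Two forms are isomorphic if and only if the actions are conjugate.

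\begin{prop}\label{point}
Every form $B$ of $\bD^d$ has an $F$-rational point.
\end{prop}
\begin{proof}
The group $G$ acts on $B(L)=\fm_L^d$ by $\sigma*u=\varphi_\sigma(\sigma(u))$, where $\varphi_\sigma$ is an automorphism of $\bD_L^d$. We have to find a fixed point. For $u\in\fm_L^d$, we put $\delta(u)=\max_\sigma\|\sigma*u-u\|<1$. We take $a$ as in \eqref{weight} with $|a|^2\delta(0)<1$.

Let $u$ be a point such that $\delta=\delta(u)\leq\delta(0)$. We translate the coordinates so that $u=0$. Then we have
\[
 \sigma*w=c_\sigma+A_\sigma\sigma(w)+O(\|w\|^2)
\]
with $\|c_\sigma\|\leq\delta$ and $\|A_\sigma\|\leq1$. Taking $w=c_\tau=\tau*0$, we obtain
\[
 c_{\sigma\tau}=c_\sigma+A_\sigma\sigma(c_\tau)+O(\delta^2).
\]
We put $u'=\sum_\tau\tau(a)c_\tau$. Then $\|u'\|\leq|a|\delta<1$, and
\[
 \sigma*u'=c_\sigma+\sum_\tau\sigma\tau(a)(c_{\sigma\tau}-c_\sigma)+O(|a|^2\delta^2)
 =u'+O(|a|^2\delta^2).
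\]
Thus we have found $u'$ with $\|u'-u\|\leq|a|\delta(u)$ and $\delta(u')\leq|a|^2\delta(u)^2$. Iterating this construction from the origin, we get a sequence that converges in $\fm_L^d$ to a fixed point.
\end{proof}

\subsection{Classification}\label{ssCl}
Reduction of coefficients $R\to k_L[[x_1,\ldots,x_d]]$ is compatible with substitutions by automorphisms of $\bD_L^d$. Hence a form split by $L$ gives a semilinear action of $G$ on $k_L[[x_1,\ldots,x_d]]$. It is well-defined up to conjugation by $k_L$-algebra automorphisms. We call it the reduction of the form.

\begin{thm}\label{class}
Reduction gives a bijection from the set of isomorphism classes of forms of $\bD^d$ split by $L$ to the set of conjugacy classes of semilinear actions of $G$ on $k_L[[x_1,\ldots,x_d]]$.
\end{thm}
\begin{proof}
We put $J=(x_1,\ldots,x_d)\subset R$, and consider only automorphisms that preserve $J$. For $n\geq1$, the $\cO_L$-algebra automorphisms of $R/J^{n+2}$ that are trivial modulo $J^{n+1}$ form the additive group
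\[
 M_n=\Hom_{\cO_L}(J/J^2,J^{n+1}/J^{n+2}).
\]
Those with trivial reduction form the subgroup $\fm_LM_n$. The conjugation action of a semilinear automorphism on $M_n$ depends only on its action on $J/J^2$.

We show the surjectivity. Let an action on $k_L[[x_1,\ldots,x_d]]$ be given. Its truncation in degrees at most $1$ lifts to $R/J^2$ by Lemma \ref{linear}. Assume that we have a lift to $R/J^{n+1}$. We extend the action of each $\sigma$ to a semilinear automorphism of $R/J^{n+2}$ with the prescribed reduction. The failure of these automorphisms to form an action is a $2$-cocycle with values in $\fm_LM_n$. By Lemma \ref{van}, we can correct them by elements of $\fm_LM_n$ to obtain an action. Passing to the limit, we get the required action on $R$.

We show the injectivity. Take two forms with conjugate reductions. By Proposition \ref{point}, we may assume that both actions on $R$ preserve $J$. Every automorphism of $k_L[[x_1,\ldots,x_d]]$ lifts to $R$, so we may assume that the reductions are equal. By Lemma \ref{linear}, we may further assume that the actions agree modulo $J^2$. If they agree modulo $J^{n+1}$, their difference modulo $J^{n+2}$ is a $1$-cocycle with values in $\fm_LM_n$. By Lemma \ref{van}, they agree modulo $J^{n+2}$ after we conjugate one of them by an automorphism that is trivial modulo $J^{n+1}$ and has trivial reduction. The product of these automorphisms converges $J$-adically, and conjugates one action into the other.
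\end{proof}

\begin{cor}\label{nott}
{\rm 1.} Assume that $k$ is algebraically closed. Then the forms of $\bD^d$ over $F$ are classified by the conjugacy classes of homomorphisms $G_F\to\Aut_k(k[[x_1,\ldots,x_d]])$ with open kernel. \\
{\rm 2.} The isomorphism classes of forms of $\bD^d$ over $F$ are in natural bijection with those over the tilt $F^\flat$.
\end{cor}
\begin{proof}
We take the union over $L$ in Theorem \ref{class}. For the claim 2, we use that tilting identifies the finite Galois extensions of $F$ and $F^\flat$, compatibly with Galois groups and residue fields (\cite[Theorem 3.7]{Sch}).
\end{proof}

\begin{rem}
If $d=1$, $k=\ol{k}$ and $|F^\times|$ is divisible, then $G_F$ is a pro-$p$ group, and the homomorphisms in Corollary \ref{nott} take values in the Nottingham group. The semilinearity is essential for the surjectivity in Theorem \ref{class}. Many actions of finite groups on $\ol{k}[[x]]$ have no lift to characteristic zero that acts trivially on the coefficients (cf.~\cite{CGH}).
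\end{rem}

\subsection{Exhaustion by polydiscs}\label{ssEx}
We take $\eta\in|F^\times|$ with $\eta>1$, and $a$ as in \eqref{weight} with $|a|\leq\eta$.

\begin{lem}\label{basis}
Let $G$ act semilinearly on $\cO_L^d$. Then $L^d$ has a basis consisting of invariant vectors whose matrix $g$ satisfies $\|g\|\leq1$ and $\|g^{-1}\|\leq\eta^4$.
\end{lem}
\begin{proof}
Every finite-dimensional normed $F$-vector space has a basis $(e_i)$ such that $\|\sum c_ie_i\|\geq\eta^{-1}\max|c_i|\|e_i\|$ for all $c_i\in F$ (\cite[2.6]{BGR}). Let $(b_j)$ be such a basis of $L$, and let $(b_j^*)$ be its dual basis for the trace form. Then we have $|\Tr_{L/F}(b_j^*z)|\leq\eta|z|/|b_j|$ for $z\in L$. Taking $z=a/b_j^*$, we obtain $|b_j||b_j^*|\leq\eta^2$.

The sum $\sum_jb_j^*\sigma(b_j)$ is $1$ for $\sigma=1$, and $0$ otherwise. Hence any $v\in L^d$ is written as
\[
 v=\sum_jb_j^*v_j,\quad\textrm{where}\quad
 v_j=\sum_\sigma\sigma(b_jv)\in(L^d)^G
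 \quad\textrm{and}\quad |b_j^*|\|v_j\|\leq\eta^2\|v\|.
\]
We take a basis $(e_i)$ of $(L^d)^G$ as above, scaled so that $\eta^{-1}\leq\|e_i\|\leq1$. It is an $L$-basis of $L^d$. The coordinates of $v_j$ in this basis are bounded by $\eta^2\|v_j\|$. Hence those of $v$ are bounded by $\eta^4\|v\|$.
\end{proof}

\begin{prop}\label{exhaust}
Let $B$ be a form of $\bD^d$. Every compact subset of $B$ is contained in an open subspace isomorphic to $\bD^d_F$.
\end{prop}
\begin{proof}
By Proposition \ref{point}, we may assume that $G$ fixes the origin of $B_L=\bD_L^d$. Then $G$ preserves every $\bD^d_L(t)$ with $t\leq1$. We apply Lemma \ref{basis} to $J/J^2$. We get a tuple $gx$ of linear forms that are invariant modulo $J^2$. We put $y=\Av(gx)$. This is a tuple of invariant functions, and we have
\[
 g^{-1}y=x+h(x),
\]
where $h$ has only terms of degree at least $2$, with coefficients bounded by $\eta^5$. After rescaling, we see that $x+h(x)$ is an automorphism of $\bD_L^d(\eta^{-5})$ that preserves each smaller polydisc $\bD_L^d(t)$. Hence $y$ maps $\bD^d_L(\eta^{-5})$ isomorphically onto $g\bD^d_L(\eta^{-5})$, which contains $\bD_L^d(\eta^{-9})$. We put
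\[
 \Omega=\bD^d_L(\eta^{-5})\cap y^{-1}\bigl(\bD^d_L(\eta^{-9})\bigr).
\]
Then $\Omega$ is stable under $G$, and $y$ identifies its image in $B$ with $\bD_F^d(\eta^{-9})\simeq\bD^d_F$. Since $\|g\|\leq1$, the space $\Omega$ contains $\bD_L^d(\eta^{-9})$. We obtain the claim by letting $\eta$ tend to $1$.
\end{proof}

\section{Torsors under $p$-groups}\label{Tors}
\subsection{Monomial points}\label{ssMon}
We say that $r=(r_1,\ldots,r_d)\in\bR_{>0}^d$ is independent if the $r_i$ are multiplicatively independent modulo $|C^\times|$. For such an $r$, there is a unique point $\xi_r$ of the analytic affine space over $F$ at which $|x_i|=r_i$ for all $i$. Its completed residue field is
\[
 F_r=\Bigl\{\sum_{\nu\in\bZ^d}c_\nu x^\nu \Bigm| c_\nu\in F,\ |c_\nu|r^\nu\to0\Bigr\},
\]
with the absolute value $\max_\nu|c_\nu|r^\nu$. For a non-zero element, the maximum is attained at exactly one $\nu$, which we call the dominant exponent. We use the same notation over $C$. The residue field of $C_r$ is $\ol{k}$.

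\begin{lem}\label{maxpr}
Let $r$ be independent with $r_i<1$ for all $i$. Let $W$ be a $\bZ/p\bZ$-torsor over $\bB^d_C(1)$ whose fiber at $\xi_r$ is trivial. Then $W$ is trivial over $\bB^d_C(r)$.
\end{lem}
\begin{proof}
The ring $A$ of functions on $\bB^d_C(r)$ consists of the elements of $C_r$ with exponents in $\bZ_{\geq0}^d$. For $g\in C_r$, let $g_+\in A$ be the sum of the terms of $g$ with such exponents.

Assume that $C$ has characteristic $p$. Then $W$ is defined by $z^p-z=f$, and $f=g^p-g$ for some $g\in C_r$. The map $g\mapsto g_+$ is additive and commutes with the $p$-th power map. Hence we have $f=g_+^p-g_+$.

Assume that $C$ has characteristic zero. Since the Tate algebra is factorial, $W$ is defined by $z^p=f$ for a unit $f$. Multiplying $f$ by a constant, we may assume that $|f-1|<1$. We have $f=g^p$ for some $g\in C_r$, and then $|g-1|<1$. Hence $g_+$ is a unit of $A$ with $|g_+-1|<1$. Suppose that $g\neq g_+$. We write $g=g_+(1+w)$. Then $0<|w|<1$. The dominant exponent $\nu$ of $w$ is that of $g-g_+$, so it does not lie in $\bZ_{\geq0}^d$. On the other hand, we have
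\[
 pw+\binom{p}{2}w^2+\cdots+w^p=fg_+^{-p}-1\in A.
\]
The terms other than $pw$ and $w^p$ are smaller than $pw$. Further, $|pw|\neq|w^p|$, because $\nu\neq0$ and $r$ is independent. Therefore the dominant exponent of the left hand side is $\nu$ or $p\nu$. This is a contradiction. Hence $g\in A$.
\end{proof}

\subsection{Descent of monomial fields}\label{ssDes}
\begin{prop}\label{field}
Let $r$ be independent. Let $E$ be a finite separable extension of $F_r$ such that $E_C=E\otimes_{F_r}C_r$ is a field. Then $E$ is isometrically isomorphic over $F$ to $F_\rho$ for some independent $\rho\in\bR_{>0}^d$.
\end{prop}
\begin{proof}
By the generalized stability theorem \cite[Theorem 1.1]{Kuh}, the valued subfield $C(x_1,\ldots,x_d)$ of $C_r$ is defectless. By Krasner's lemma, the degree of a finite separable extension of $C_r$ is therefore the product of its ramification index and its residue degree. Hence $E_C$ is totally ramified over $C_r$, and its residue field is $\ol{k}$. The group
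\[
 \Lambda=|E_C^\times|/|C^\times|
\]
is torsion-free and contains $\bZ^d$ with finite index. Thus it is free of rank $d$. The group $G_F$ acts on $E_C$ by isometries, and $E\otimes_F\ol{F}$ is dense in $E_C$.

We show that $E^\times\to\Lambda$ is surjective. Any class in $\Lambda$ is represented by an element $w\in E\otimes_FL$ for a finite Galois extension $L$ of $F$. The residue classes of the elements $\sigma(w)/w$ form a cocycle of $G_F$ with finitely many values in $\ol{k}{}^\times$. Enlarging $L$, we may regard it as a cocycle of $G=\Gal(L/F)$ with values in $k_L^\times$. It lifts to a cocycle with values in $\cO_L^\times$ by Lemma \ref{linear} for $d=1$. By Hilbert's Theorem 90, the lift is $\sigma\mapsto\sigma(\mu)/\mu$ for some $\mu\in L^\times$. We put $w'=w/\mu$. Then $|\sigma(w')-w'|<|w'|$ for all $\sigma\in G$. By \eqref{avest}, we have $|\Av(w')-w'|<|w'|$ if $|a|$ is close to $1$. Hence $\Av(w')\in E^\times$ has the same class as $w$.

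We take $u_1,\ldots,u_d\in E^\times$ that give a basis of $\Lambda$, and put $\rho_i=|u_i|$. Then $\rho$ is independent, and the $u_i$ define isometric embeddings $F_\rho\subset E$ and $C_\rho\subset E_C$.

We show that $C_\rho=E_C$. Let $w_1,\ldots,w_m\in E_C^\times$ be elements whose absolute values represent the classes of $|E_C^\times|/|C_r^\times|$. They form an orthogonal basis of $E_C$ over $C_r$. Hence the elements $x^\nu w_j$ form an orthogonal topological basis over $C$. Each of the finitely many elements $x_i$ and $w_j$ has the form
\begin{equation}\label{mono}
 cu^\lambda(1+O(\delta))\quad\textrm{with $c\in C^\times$ and $\lambda\in\bZ^d$},
\end{equation}
for one constant $\delta<1$. The elements of this form make a group, so every $x^\nu w_j$ has the form \eqref{mono}. Therefore, for any $e\in E_C$, there is $e'\in C_\rho$ with $|e-e'|\leq\delta|e|$. Since $C_\rho$ is complete, we get $C_\rho=E_C$ by iteration.

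Finally, any $e\in E$ has a unique expansion $\sum c_\lambda u^\lambda$ with $c_\lambda\in C$. The coefficients are fixed by $G_F$, and we have $C^{G_F}=F$ by \cite{Ax}. Hence $e\in F_\rho$.
\end{proof}

\begin{lem}\label{near}
Let $Y\to\bB^d_F(1)$ be a finite \'etale morphism. Let $r$ be independent with $r_i<1$ for all $i$. Assume that $Y$ has a point above $\xi_r$ whose completed residue field is $F_\rho$ for an independent $\rho\in\bR_{>0}^d$. Then $Y(F)$ is not empty.
\end{lem}
\begin{proof}
We write $u_1,\ldots,u_d$ for the variables of $F_\rho$. By the assumption, the image of $Y(F_\rho)$ in $\cO_{F_\rho}^d$ contains a point whose coordinates have absolute values $r_i<1$. This image is open by Hensel's lemma. Hence it contains a point $\psi\in\fm_{F_\rho}^d$ whose coordinates are Laurent polynomials in the $u_i$ over $F$.

We regard $\psi$ as a morphism from an open neighborhood of $\xi_\rho$ to $\bD^d_F$. The fiber of $\psi^*Y$ at $\xi_\rho$ has an $F_\rho$-rational point. The finite \'etale covers of the germ of an analytic space at a point are equivalent to those of the completed residue field (\cite[Theorem 3.4.1]{Berk}). Hence $\psi^*Y$ has a section over an open neighborhood $\Omega$ of $\xi_\rho$. For $\varepsilon>0$, the conditions
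\[
 e^{-\varepsilon}\rho_i\leq|u_i|\leq e^{\varepsilon}\rho_i\quad(1\leq i\leq d)
\]
define compact sets whose intersection is $\{\xi_\rho\}$. So $\Omega$ contains one of them. Since $|F^\times|$ is dense, $\Omega$ has an $F$-rational point, and its image gives a point of $Y(F)$.
\end{proof}

\subsection{Specialization}\label{ssSp}
\begin{thm}\label{spec}
Let $B$ be a form of $\bD^d$, and let $P$ be a $p$-group over $F$. Let $Y\to B$ be a $P$-torsor such that $Y_C$ is connected. Then the map
\[
 B(F)\to H^1(G_F,P);\ b\mapsto[Y_b]
\]
is surjective.
\end{thm}
\begin{proof}
Let $T$ be a $P$-torsor over $F$. The twist $\Isom_P(T\times B,Y)$ is a torsor over $B$ under the $p$-group $\Aut_P(T)$, and is isomorphic to $Y$ over $C$. It has a rational point above $b$ if and only if $Y_b\simeq T$. Replacing $Y$ by this twist, we are reduced to showing that $Y(F)$ is not empty.

The number of connected components of a finite \'etale cover of $\bD_C^d$ restricted to $\bB^d_C(t)$ does not increase with $t$. If the cover is connected, this number is $1$ for $t$ close to $1$. Hence, by Proposition \ref{exhaust}, we may assume that $B=\bD_F^d$. Restricting to a large closed polydisc and rescaling, we may then assume that $Y$ is a torsor over $\bB^d_F(1)$, and that $Y_C$ is connected over $\bB^d_C(t)$ for some $t<1$.

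These data are defined by countably many elements of $F$. Any countable subset of $F$ lies in a perfectoid subfield with a countable dense subset. Indeed, we adjoin countably many elements to make the value group dense, adjoin $p$-th roots modulo $p$ successively, and take the closure. Replacing $F$ by such a subfield, we may assume that $|C^\times|$ is countable. Then there is an independent $r$ with $t<r_i<1$ for all $i$.

We claim that $Y_C$ has only one point above $\xi_r$. If not, the stabilizer of such a point is a proper subgroup of the $p$-group $P(C)$. It is contained in a normal subgroup $P'$ of index $p$. Then $Y_C/P'$ is a $\bZ/p\bZ$-torsor with trivial fiber at $\xi_r$. By Lemma \ref{maxpr}, it is trivial over $\bB_C^d(t)$. This contradicts the choice of $t$.

Hence the fiber of $Y$ at $\xi_r$ is given by a field $E$ that satisfies the assumption of Proposition \ref{field}. Now Lemma \ref{near} gives a rational point of $Y$.
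\end{proof}

The assumption on $F$ cannot be weakened in Proposition \ref{point} or in Theorem \ref{spec}.

\begin{prop}\label{converse}
For a non-archimedean field $F$ of residue characteristic $p$, the following conditions are equivalent.
\begin{enumerate}
\item The field $F$ is perfectoid.
\item Every form of $\bD^1$ over $F$ has a rational point.
\item Every geometrically connected torsor over $\bD^1_F$ under a $p$-group over $F$ has a rational point.
\end{enumerate}
\end{prop}
\begin{proof}
We have seen that 1 implies 2 and 3. Assume that 2 or 3 holds.

Suppose that $F$ has characteristic zero. For $b\in F^\times$, we consider the $\mu_p$-torsor $z^p=b(1+px)$ over $\bD^1_F$. Over $\ol{F}$, it is the disc $|zb^{-1/p}-1|<|p|^{1/p}$. So it is a geometrically connected torsor and also a form of $\bD^1$. Hence it has a rational point. This shows that $|F^\times|$ is $p$-divisible and that every element of $\cO_F$ is a $p$-th power modulo $p$.

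Suppose that $F$ has characteristic $p$. We take $0\neq\varpi\in\fm_F$. For $b\in F$ and $n\geq1$, we consider the $\bZ/p\bZ$-torsor
\[
 z^p-z=b\varpi^{-pn}+\varpi^{-p}x
\]
over $\bD^1_F$. It becomes the disc $|z-\alpha|<|\varpi|^{-1}$ after adjoining a root $\alpha$ of $\alpha^p-\alpha=b\varpi^{-pn}$. Hence it has a rational point $(x_n,z_n)$. The sequence $\varpi^nz_n$ is bounded, and
\[
 (\varpi^nz_n)^p-b=\varpi^{pn}z_n+\varpi^{pn-p}x_n
\]
tends to $0$. Since $F$ is complete, $b$ is a $p$-th power.
\end{proof}

\begin{rem}\label{nonp}
Theorem \ref{spec} fails for general finite groups. Let $F$ be the completed perfection of $\ol{\bF}_p((t))$. Let $Z$ be a smooth projective curve $z^p-z=x^m$ of positive genus over $\ol{\bF}_p$. For a prime $\ell\neq p$, let $Y\to Z$ be the maximal abelian \'etale cover of exponent $\ell$, with group $A$. Then $Y$ is Galois over the $x$-line, and \'etale outside $\infty$. It is geometrically connected over $\bB^1_F(1)$, and hence over every larger disc. There is a non-trivial homomorphism $c\colon G_F\to A$. If $c$ were the class of a fiber, then $Y\to Z$ would have a non-trivial fiber at a point of $Z(F)$. This is impossible, because $Z(F)=Z(\cO_F)$ and $\cO_F$ is strictly henselian.
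\end{rem}

\section{Non-abelian Kummer map}\label{Kum}
\subsection{Sections and formal fibers}\label{ssSec}
Let $X$ be a smooth geometrically connected variety over $F$ of dimension $d$. Let $\Pi$ be the maximal pro-$p$ quotient of $\pi_1(X_{\ol{F}})$. The fundamental group of $X$ has a quotient $\pi$ that fits into an exact sequence
\[
 1\to\Pi\to\pi\to G_F\to1.
\]
We write $\Sect(\pi)$ for the set of continuous sections of $\pi\to G_F$ up to conjugation by $\Pi$, and use the same notation for quotients of $\pi$. In the sequel, $U$ runs through the open subgroups of $\Pi$ that are normal in $\pi$. We give $\Sect(\pi)$ the coarsest topology for which the maps to the discrete sets $\Sect(\pi/U)$ are continuous. A point $x\in X(F)$ gives a section $s_x$, and we obtain the map
\[
 \kappa\colon X(F)\to\Sect(\pi).
\]
If we take $x$ as the base point, then $G_F$ acts on $\Pi$ through $s_x$, and $\Sect(\pi)$ is identified with $H^1(G_F,\Pi)$.

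\begin{defn}
A potential smooth model of $X$ consists of a finite Galois extension $L$ of $F$ and a smooth separated $\cO_L$-scheme $\cX$ of finite presentation with generic fiber $X_L$, such that the action of $\Gal(L/F)$ on $X_L$ extends to $\cX$.
\end{defn}

For example, the smooth locus of the stable model of a proper curve of genus at least $2$ is a potential smooth model. We fix a potential smooth model $\cX$. The group $G_F$ acts on $\cX(\ol{k})$. Let $\ol{x}$ be a fixed point of this action. After enlarging $L$, the formal fiber of $\cX$ at $\ol{x}$ is isomorphic to $\bD^d_L$. It is stable under $\Gal(L/F)$. Hence it descends to an open subspace $B_{\ol{x}}\subset X^{\mathrm{an}}$, which is a form of $\bD^d$. By Proposition \ref{point}, there is a point $x\in B_{\ol{x}}(F)$. We take $x$ as the base point. Let
\[
 I_x\subset\Pi
\]
be the image of the fundamental group classifying the finite \'etale covers of $(B_{\ol{x}})_C$.

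Let $\zeta$ be the generic point of the component of $\cX_{\ol{k}}$ that contains $\ol{x}$. The local ring of $\cX_{\cO_{\ol{F}}}$ at $\zeta$ is a valuation ring of the function field of $X_{\ol{F}}$. So we can speak of the inertia subgroups of $\Pi$ at $\zeta$.

\begin{prop}\label{inertia}
{\rm 1.} The group $I_x$ is an inertia subgroup of $\Pi$ at $\zeta$. \\
{\rm 2.} Assume that $\cX$ is proper. Let $\Pi_0$ be the maximal pro-$p$ quotient of $\pi_1(\cX_{\ol{k}})$. Then $I_x$ is the kernel of the specialization map $\Pi\to\Pi_0$.
\end{prop}

We postpone the proof to Subsection \ref{ssIn}.

\subsection{Image of the Kummer map}\label{ssIm}
\begin{thm}\label{local}
For every $U$, the image of $B_{\ol{x}}(F)$ in $H^1(G_F,\Pi/U)$ is equal to the image of $H^1(G_F,I_xU/U)$. The closure of $\kappa(B_{\ol{x}}(F))$ in $H^1(G_F,\Pi)$ is the image of $H^1(G_F,I_x)$.
\end{thm}
\begin{proof}
Let $Y\to X$ be the cover given by the open subgroup $Us_x(G_F)$ of $\pi$. It is a torsor under the $p$-group $\Pi/U$ over $F$, with a distinguished rational point above $x$. For $b\in X(F)$, the class $\kappa(b)$ modulo $U$ is the class of the fiber $Y_b$.

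Let $Y'$ be the connected component of $Y^{\mathrm{an}}|_{B_{\ol{x}}}$ that contains the distinguished point. It is geometrically connected, because it has a rational point. Its stabilizer is $I_xU/U$ by the definition of $I_x$. In particular, this subgroup is stable under $G_F$, and $Y^{\mathrm{an}}|_{B_{\ol{x}}}$ is induced from the $I_xU/U$-torsor $Y'$. We obtain the first assertion by applying Theorem \ref{spec} to $Y'$.

It follows that the image of $H^1(G_F,I_x)$ lies in the closure of $\kappa(B_{\ol{x}}(F))$. Conversely, let $s$ be a section in the closure. For each $U$, the set of $g\in\Pi$ satisfying
\[
 gs(G_F)g^{-1}\subset I_xUs_x(G_F)
\]
is closed and non-empty. These sets decrease with $U$, so they have a common element $g$. Then $gsg^{-1}$ differs from $s_x$ by a continuous cocycle with values in $I_x$.
\end{proof}

Assume that $\cX$ is proper, and let $N$ be the kernel of $\Pi\to\Pi_0$. It is normal in $\pi$, because the Galois action extends to $\cX$. Let $\ol{x}\in\cX(\ol{k})^{G_F}$. By Theorem \ref{local} and Proposition \ref{inertia}.2, all points of $B_{\ol{x}}(F)$ give the same element of $\Sect(\pi/N)$. We denote it by $s_{\ol{x}}$. If $L=F$, it is the pull-back along $G_F\to G_k$ of the section defined by $\ol{x}\in\cX(k)$.

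\begin{thm}\label{proper}
Let $\cX$ be a proper potential smooth model of $X$. \\
{\rm 1.} The reduction map $X(F)\to\cX(\ol{k})^{G_F}$ is surjective. \\
{\rm 2.} The closure of $\kappa(X(F))$ in $\Sect(\pi)$ is the inverse image of the closure of
\[
 \bigl\{s_{\ol{x}} \bigm| \ol{x}\in\cX(\ol{k})^{G_F}\bigr\}\subset\Sect(\pi/N).
\]
\end{thm}
\begin{proof}
The claim 1 is Proposition \ref{point} applied to $B_{\ol{x}}$. In the claim 2, one inclusion follows from the continuity of $\Sect(\pi)\to\Sect(\pi/N)$. Let $s$ be a section in the inverse image, and fix $U$. Then $s$ agrees with some $s_{\ol{x}}$ in $\Sect(\pi/NU)$. We take a base point $x\in B_{\ol{x}}(F)$. After conjugation, $s$ modulo $U$ differs from $s_x$ by a cocycle with values in $NU/U$. We have $N=I_x$ by Proposition \ref{inertia}.2. Hence, by Theorem \ref{local}, $s$ agrees modulo $U$ with the section of a rational point.
\end{proof}

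If $k$ is finite, the set of the $s_{\ol{x}}$ is finite, and there is no need to take its closure.

\begin{cor}\label{dense}
The map $\kappa$ has dense image in each of the following cases.
\begin{enumerate}
\item $X$ has a smooth proper model over $\cO_F$ whose special fiber has a rational point and satisfies $H^1(\cX_{\ol{k}},\bZ/p\bZ)=0$.
\item $F$ has characteristic zero, and $X=\mathbb{A}^1_F\setminus\{a_1,\ldots,a_m\}$, where the $a_i\in\cO_F$ have distinct reductions that do not exhaust $k$.
\end{enumerate}
In both cases, any geometrically connected torsor over $X$ under a $p$-group $P$ over $F$ has every $P$-torsor over $F$ as a fiber.
\end{cor}
\begin{proof}
By Theorem \ref{spec} and Theorem \ref{local}, it suffices to find $x$ with $I_x=\Pi$. In the first case, $\Pi_0$ is trivial, and we apply Proposition \ref{inertia}.2.

In the second case, we use the model $\mathbb{A}^1_{\cO_F}\setminus\{a_1,\ldots,a_m\}$ with coordinate $t$. We take $x\in\cO_F$ with $\ol{x}\neq\ol{a}_i$ for all $i$. If $I_x\neq\Pi$, some connected $\bZ/p\bZ$-cover of $X_{\ol{F}}$ is trivial over $(B_{\ol{x}})_C$. It is given by $z^p=f$ with $f=\prod_i(t-a_i)^{n_i}$, where not all $n_i$ are divisible by $p$. Then $f$ is a $p$-th power in $\cO_C[[t-x]]$. Hence the logarithmic derivative $\sum_in_i/(t-\ol{a}_i)$ of its reduction vanishes. This is a contradiction.
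\end{proof}

\begin{rem}
{\rm 1.} Let $K$ be a deeply ramified algebraic extension of $\bQ_p$, with completion $F$. Then $G_K=G_F$. For a smooth $K$-variety $Y$, the set $Y(K)$ is dense in $Y(F)$, because $K$ is henselian. Applying this to the twisted covers, we see that Theorem \ref{local}, Theorem \ref{proper} and Corollary \ref{dense} hold also over $K$. \\
{\rm 2.} Let $\cX$ be an abelian scheme over $\cO_K$ with formal group $\widehat{\cX}$, and let $x=0$. Then $\Pi=T_pX$ and $I_x=T_p\widehat{\cX}$. Theorem \ref{local} says that $\widehat{\cX}(\fm_K)$ and $H^1(G_K,\widehat{\cX}[p^n])$ have the same image in $H^1(G_K,X[p^n])$. Thus we recover the result of \cite{CG} in this case.
\end{rem}

\subsection{Proof of Proposition \ref{inertia}}\label{ssIn}
We use the following two theorems.
\begin{itemize}
\item
The formal fibers of a reduced equidimensional strictly affinoid space over $C$ at the closed points of its canonical reduction are connected (\cite[Satz 6.1]{Bosch}).
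\item
Let $\cZ$ be a smooth scheme over a valuation ring. Let $\Sigma$ be a closed subset of codimension at least $2$ in the generic fiber and at least $1$ in the other fibers. Then restriction is an equivalence between the finite \'etale covers of $\cZ$ and those of $\cZ\setminus\Sigma$ (\cite{GL}).
\end{itemize}

\begin{lem}\label{degp}
Let $\cZ$ be a smooth separated $\cO_{\ol{F}}$-scheme of finite presentation with connected special fiber, and let $\ol{z}\in\cZ(\ol{k})$. For a $\bZ/p\bZ$-torsor $W$ over $\cZ_{\ol{F}}$, the following conditions are equivalent.
\begin{enumerate}
\item The torsor $W_C$ is trivial over the formal fiber at $\ol{z}$.
\item The inertia group of $W$ at the generic point $\zeta$ of $\cZ_{\ol{k}}$ is trivial.
\item The torsor $W$ extends to a $\bZ/p\bZ$-torsor over $\cZ$.
\end{enumerate}
\end{lem}
\begin{proof}
Assume 1. We take an affine open neighborhood of $\ol{z}$ in $\cZ$. Let $V$ be the generic fiber of its formal completion. This is an affinoid over $C$ with smooth irreducible reduction. Its spectral norm is the absolute value given by $\zeta$. Let $V'$ be the inverse image of $V$ in $W_C^{\mathrm{an}}$, and let $\widetilde{V}'$ be its canonical reduction.

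The inverse image of the formal fiber at $\ol{z}$ has $p$ connected components, which are permuted transitively by $\bZ/p\bZ$. By the theorem of Bosch, they are the formal fibers of $V'$ at the points above $\ol{z}$. Hence $\bZ/p\bZ$ acts non-trivially on $\widetilde{V}'$. The spectral norm of $V'$ is the maximum of the absolute values lying above $\zeta$. So the coordinate ring of $\widetilde{V}'$ embeds into the product of their residue fields. If the inertia group were $\bZ/p\bZ$, there would be only one such absolute value, and the action on its residue field would be trivial. Therefore 2 holds.

Assume 2. Then the normalization of $\cO_{\cZ,\zeta}$ in $W$ is a $\bZ/p\bZ$-torsor. Spreading it out, we extend $W$ to the union of $\cZ_{\ol{F}}$ and an open neighborhood of $\zeta$. The complement of this union is nowhere dense in the special fiber. Hence we get 3 by the purity theorem above.

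Finally, 3 implies 1, because an \'etale morphism induces isomorphisms between formal fibers at $\ol{k}$-points.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inertia}]
We fix $U$. Let $Y\to X_{\ol{F}}$ be the corresponding pointed $\Pi/U$-torsor. We put $H=I_xU/U$.

We prove the claim 1. Let $S$ be the generic fiber of the henselization of $\cX_{\cO_{\ol{F}}}$ at $\ol{x}$. It is connected, and $x$ defines a point of it. Let $H_1\subset\Pi/U$ be the image of $\pi_1(S,x)$. There is an affine \'etale neighborhood $(\cZ,\ol{z})$ of $\ol{x}$ with connected special fiber such that $Y|_{\cZ_{\ol{F}}}$ is induced from a pointed $H_1$-torsor $Y_1$. The formal fibers at $\ol{z}$ and $\ol{x}$ are isomorphic, so $H\subset H_1$. Let $H_2\subset H_1$ be an inertia group of $Y_1$ at the generic point of $\cZ_{\ol{k}}$. Since $\cZ$ is \'etale over $\cX_{\cO_{\ol{F}}}$, the group $H_2$ is an inertia group of $Y$ at $\zeta$.

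Suppose that $H$ or $H_2$ is a proper subgroup of $H_1$. Then it is contained in a normal subgroup $H'\subset H_1$ of index $p$. The torsor $Y_1/H'$ satisfies the condition 1 or 2 in Lemma \ref{degp}. Hence it extends to $\cZ$, and is trivial over $S$. This contradicts the definition of $H_1$. Therefore $H=H_1=H_2$.

Thus, for each $U$, the valuations of the function field of $Y$ above $\zeta$ with inertia group $I_xU/U$ form a non-empty finite set. These sets form a projective system. An element of the limit has inertia group $I_x$.

We prove the claim 2. The finite \'etale covers of $\cX_{\cO_{\ol{F}}}$ and of $\cX_{\ol{k}}$ are equivalent, because $\cX$ is proper and $\cO_{\ol{F}}$ is henselian. These covers are trivial over the formal fiber at $\ol{x}$, so $I_x\subset N$. Let $\cZ\to\cX_{\cO_{\ol{F}}}$ now be the pointed finite \'etale cover given by $NU$. Its special fiber is connected, and $Y\to\cZ_{\ol{F}}$ is a connected $NU/U$-torsor.

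Suppose that $H\neq NU/U$. We take a normal subgroup $H'\subset NU/U$ of index $p$ that contains $H$. The torsor $Y/H'$ over $\cZ_{\ol{F}}$ is trivial over the formal fiber containing the base point. By Lemma \ref{degp}, it extends to a finite \'etale cover of $\cZ$, which is also a finite \'etale cover of $\cX_{\cO_{\ol{F}}}$. Its monodromy group over $X_{\ol{F}}$ is a $p$-group. Hence $N$ acts trivially on the fiber $(\Pi/U)/H'$. This gives $NU/U\subset H'$, which is a contradiction. Therefore $I_xU=NU$ for all $U$, and we obtain $I_x=N$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ax} J.~Ax, Zeros of polynomials over local fields---the Galois action, J. Algebra 15 (1970), 417--428.
\bibitem{Berger} L.~Berger, Repr\'esentations de de Rham et normes universelles, Bull. Soc. Math. France 133 (2005), 601--618.
\bibitem{Berk} V.~G.~Berkovich, \'Etale cohomology for non-Archimedean analytic spaces, Publ. Math. IH\'ES 78 (1993), 5--161.
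\bibitem{Bosch} S.~Bosch, Eine bemerkenswerte Eigenschaft der formellen Fasern affinoider R\"aume, Math. Ann. 229 (1977), 25--45.
\bibitem{BGR} S.~Bosch, U.~G\"untzer and R.~Remmert, Non-Archimedean analysis, Grundlehren Math. Wiss. 261, Springer, 1984.
\bibitem{CGH} T.~Chinburg, R.~Guralnick and D.~Harbater, The local lifting problem for actions of finite groups on curves, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011), 537--605.
\bibitem{CG} J.~Coates and R.~Greenberg, Kummer theory for abelian varieties over local fields, Invent. Math. 124 (1996), 129--174.
\bibitem{Duc} A.~Ducros, Toute forme mod\'er\'ement ramifi\'ee d'un polydisque ouvert est triviale, Math. Z. 273 (2013), 331--353.
\bibitem{FT} L.~Fantini and D.~Turchetti, Galois descent of semi-affinoid spaces, Math. Z. 290 (2018), 1085--1114.
\bibitem{GR} O.~Gabber and L.~Ramero, Almost ring theory, Lecture Notes in Math. 1800, Springer, 2003.
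\bibitem{GL} N.~Guo and F.~Liu, Purity and quasi-split torsors over Pr\"ufer bases, J. \'Ec. polytech. Math. 11 (2024).
\bibitem{Hoshi} Y.~Hoshi, Existence of nongeometric pro-$p$ Galois sections of hyperbolic curves, Publ. Res. Inst. Math. Sci. 46 (2010), 829--848.
\bibitem{Kaz} D.~Kazhdan, On $\varepsilon$-representations, Israel J. Math. 43 (1982), 315--323.
\bibitem{Kim} M.~Kim, The unipotent Albanese map and Selmer varieties for curves, Publ. Res. Inst. Math. Sci. 45 (2009), 89--133.
\bibitem{Kuh} F.-V.~Kuhlmann, Elimination of ramification I: the generalized stability theorem, Trans. Amer. Math. Soc. 362 (2010), 5697--5727.
\bibitem{Pon} G.~Ponsinet, Universal norms and the Fargues--Fontaine curve, preprint, 2020.
\bibitem{Ray} M.~Raynaud, $p$-groupes et r\'eduction semi-stable des courbes, in: The Grothendieck Festschrift III, Birkh\"auser, 1990, 179--197.
\bibitem{Sch} P.~Scholze, Perfectoid spaces, Publ. Math. IH\'ES 116 (2012), 245--313.
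\bibitem{Stix} J.~Stix, Rational points and arithmetic of fundamental groups, Lecture Notes in Math. 2054, Springer, 2013.
\bibitem{Tate} J.~Tate, $p$-divisible groups, in: Proceedings of a Conference on Local Fields (Driebergen, 1966), Springer, 1967, 158--183.
\end{thebibliography}

\end{document}
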